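\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\ha}{\widehat a}
\newcommand{\uin}{u^{\rm in}}
\newcommand{\uout}{u^{\rm out}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf A Schur Complement Based Sweep for Optimal Low-Rank Approximation of Elliptic Problems with Rough Coefficients and Extensions}
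\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal rate of low-rank approximation for second order elliptic problems in $\R^d$ whose coefficients are only bounded and measurable. Solutions in a cube are known to be approximable on a smaller cube by $n$ functions with error $\exp(-cn^{1/d})$, while constant coefficients give $\exp(-cn^{1/(d-1)})$. We prove that the latter rate holds for all coefficients, with the sharp dependence on the contrast and the overlap, and also for finite element solutions on any shape-regular mesh. The proof proceeds one layer at a time, and its extension to indefinite problems borrows from the Schur complement based semi-proximal ADMM of Li, Sun and Toh a small semidefinite term that restores definiteness. It follows that separated blocks of inverse stiffness matrices and of their Schur complements have $\varepsilon$-rank $O(\log^{d-1}(1/\varepsilon))$, and that the super-exponential decay conjectured in numerical homogenization is true. For indefinite problems with wave number $k$ we show that the worst-case rank of the Green's operator between separated sets has the exact order $k^{d-1}L^{(d-1)/d}+L^{d-1}$, where $L$ is the logarithm of the stability constant over the accuracy.
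\end{abstract}

\section{Introduction}

Our subject is the number of degrees of freedom that a solution of an elliptic equation can carry across a region free of sources, when the coefficients have no regularity. The basic example is the diffusion equation
\begin{equation}\label{eq:diff}
-{\rm div}(A\nabla u)=g\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega,
\end{equation}
where $\Omega\subset\R^d$ is open, $d\ge2$, and $A$ is a measurable real symmetric matrix function with $I\preceq A\preceq\kappa I$. The solution is sought in a space $V\subset H_0^1(\Omega)$, and all functions are extended by zero to $\R^d$. Put $D_r:=(-r,r)^d$ and $\norm{u}_{A,S}^2:=\int_SA\nabla u\cdot\nabla\bar u$. For an open cube $D$, let $V(D)$ be the closure in $H^1(D)$ of the restrictions of the elements of $V$, and let
\[
\cH(D):=\Big\{u\in V(D):\ \int_DA\nabla u\cdot\nabla\bar\varphi=0\ \mbox{ for all $\varphi\in V$ that vanish outside $D$}\Big\}.
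\]
For an overlap $w\in(0,1]$, the Kolmogorov width
\begin{equation}\label{eq:width}
d_n:=\inf_{\dim\Psi\le n}\ \sup_{u\in\cH(D_{1+w}),\ \norm{u}_{A,D_{1+w}}\le1}\ \inf_{\psi\in\Psi}\norm{u-\psi}_{A,D_1}
\end{equation}
is the error of the best local approximation space of dimension $n$. It governs the multiscale spectral generalized finite element method.

Problem \eqref{eq:diff} belongs to a wider family, given by the forms
\begin{equation}\label{eq:form}
a(u,v):=\int_\Omega A\nabla u\cdot\nabla\bar v+(b\cdot\nabla u)\bar v+b_0u\bar v .
\end{equation}
Here the coefficients are measurable and complex, and for some $\beta\ge1$ and $k\ge1$,
\begin{equation}\label{eq:coef}
|A|\le\beta,\quad |b|\le\beta k,\quad |b_0|\le\beta k^2,\qquad {\rm Re}\,(A\zeta\cdot\bar\zeta)\ge|\zeta|^2\ \mbox{ on }D_2\setminus D_1\ \ \forall\zeta\in\mathbb C^d.
\end{equation}
The family contains the Helmholtz equation with wave number $k$ in a heterogeneous medium, with sound-soft obstacles and absorbing layers, and convection--diffusion equations with P\'eclet number $k$. We write $\norm{u}_S^2:=\int_S|\nabla u|^2+k^2|u|^2$ and give $V$ the norm $\norm{\cdot}:=\norm{\cdot}_{\R^d}$ and its inner product. Whenever we speak of the Green's operator $G$, it is assumed that for each $g\in V$ there is a unique $Gg\in V$ with $a(Gg,v)=\ip{g}{v}$ for all $v\in V$. We call $\Lambda:=\norm{G}$ the stability constant. Let $X:=D_1$ and $Y:=\R^d\setminus D_2$. A source $g$ is supported in $Y$ if $\ip{g}{v}=0$ whenever $v\in V$ vanishes on $Y$. The block of $G$ that interests us is
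\[
G_{XY}:\ \{g\in V\mbox{ supported in }Y\}\to(H^1(X),\norm{\cdot}_X),\qquad g\mapsto (Gg)|_X .
\]

The following assumption is in force throughout.

\begin{assumption}\label{ass:V}
One of the following holds.
\begin{enumerate}
\item[{\rm (C)}] $\Omega$ is an arbitrary open set and $V=H_0^1(\Omega)$.
\item[{\rm (F)}] $\Omega$ is a polyhedron with a conforming simplicial mesh whose elements satisfy $|K|\ge\varsigma\,({\rm diam}\,K)^d$ for some $\varsigma>0$, and $V$ is spanned by an arbitrary subset of the Lagrange nodal basis functions of degree $p$ that vanish on $\partial\Omega$.
\end{enumerate}
\end{assumption}

The decay of $d_n$ and of the singular values of $G_{XY}$ underlies several numerical methods. Bebendorf and Hackbusch \cite{BH} proved that the Green's function of \eqref{eq:diff} has separable approximations with $O(\log^{d+1}(1/\varepsilon))$ terms, which justifies the use of hierarchical matrices for inverse stiffness matrices. Faustmann, Melenk and Praetorius \cite{FMP} gave a fully discrete version with the same exponent. Babu\v{s}ka and Lipton \cite{BL} introduced the optimal local spaces and bounded $d_n$ by $\exp(-n^{1/(d+1)-\epsilon})$ for large $n$; see also \cite{MSD}. The best bounds known to us are those of Ma \cite{Ma}, namely $d_n\le C\exp(-cn^{1/d})$ and rank $O(\log^d(1/\varepsilon))$. For the Laplacian, harmonic polynomials give the exponent $1/(d-1)$. To our knowledge it has remained open whether rough coefficients can be worse.

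The same gap appears in two other places. In numerical homogenization, the localized orthogonal decomposition \cite{MP} uses patches of $\ell$ layers of coarse cells and has localization error $e^{-c\ell}$. Hauck and Peterseim \cite{HP} observed the much faster decay $\exp(-c\ell^{d/(d-1)})$ for suitably chosen local sources, and justified it conditionally on a conjecture in spectral geometry. In wave propagation, the rank needed between separated volumes in free space grows like $k^{d-1}$, and Engquist and Zhao \cite{EZ} studied such growth from above and below. For rough media, the estimates of which we are aware resolve the wavelength in a volume and so need order $k^d$ terms \cite{Ma}.

Our approach has a parallel in a different area. In their Schur complement based semi-proximal ADMM, Li, Sun and Toh \cite{LST} treat a chain of quadratic blocks by eliminating the blocks one at a time, in a backward and a forward sweep. They add to each block a positive semidefinite term, kept as small as possible, that makes the block definite. In our setting the blocks correspond to thin concentric layers. Each substitution step is then a contraction between the norms defined by two consecutive Schur complements, and it is a strict contraction outside a subspace whose dimension scales with the surface of the layer. For indefinite problems we follow them in adding a semidefinite term, here of small rank. We prove the following.
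\begin{itemize}
\item For \eqref{eq:diff}, $d_n\le2\exp(-c\,w\,n^{1/(d-1)}/\sqrt\kappa)$ (Theorem \ref{thm:width}). The exponent is sharp in $n$, $w$ and $\kappa$ (Proposition \ref{prop:lowwidth}).
\item For \eqref{eq:form}, if $\Lambda\le e^L$, then $G_{XY}$ is within $e^{-L}$ of an operator of rank
\[
O\big(k^{d-1}L^{(d-1)/d}+L^{d-1}\big)
\]
(Theorem \ref{thm:green}). Both terms are necessary (Theorem \ref{thm:sharp}).
\item The rank bound $O(\log^{d-1}(1/\varepsilon))$ holds for inverse stiffness matrices and Schur complements (Corollary \ref{cor:fem}), and the decay observed in \cite{HP} holds unconditionally (Corollary \ref{cor:slod}).
\end{itemize}

Several ingredients are due to others. The passage from a cut-off estimate to a contraction is Widman's hole filling \cite{Wi}. Imposing linear constraints only in a thin layer is how Ma \cite{Ma} reached the exponent $1/d$. The determinant inequality that we use is a form of Horn's \cite{Ho}. Gram determinants over nested balls were used by Colding and Minicozzi \cite{CM}, Li \cite{Li}, and Li and Wang \cite{LW} to count harmonic functions of polynomial growth, where the power $d-1$ also appears, and Section \ref{sec:sweep} is close in spirit to those arguments.

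Section \ref{sec:sweep} develops the sweep and applies it to \eqref{eq:diff}. Section \ref{sec:semi} introduces the semi-proximal term and treats \eqref{eq:form}. Section \ref{sec:ex} contains the lower bounds and the applications, and Section \ref{sec:concl} closes with what remains open.

\medskip
{\bf Notation.} The positive constants $c,C,C_1,C_2,\ldots$ depend only on $d$, on $\varsigma$ and $p$ in case (F), and on $\beta$ when \eqref{eq:form} is considered. The values of $c$ and $C$ may change from line to line. Scalars may be taken real when the data are real. For an operator $T$ between Hilbert spaces, $s_{n+1}(T)$ is its distance to the operators of rank at most $n$, and its $\varepsilon$-rank is the least $n$ with $s_{n+1}(T)\le\varepsilon$. We shall use the following standard fact: if $|\ip{Tg}{h}|\le\varepsilon\norm{g}\norm{h}$ for all $g$ and $h$ in subspaces of codimensions $n_1$ and $n_2$, then $s_{n_1+n_2+1}(T)\le\varepsilon$.

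\section{A Schur complement based sweep}\label{sec:sweep}

To motivate the argument, consider a discretized core surrounded by layers $1,\ldots,m$, and let $y_j$ collect the unknowns on the outer interface of layer $j$. After the interior unknowns are eliminated, the core has an energy matrix $S_0$ acting on $y_0$, and layer $j$ has a positive semidefinite energy matrix $\left(\begin{smallmatrix}P_j&B_j^*\\ B_j&R_j\end{smallmatrix}\right)$ acting on $(y_{j-1},y_j)$. One sweep forms the Schur complements, and a sweep in the opposite direction recovers the solution:
\[
S_j=R_j-B_j(P_j+S_{j-1})^{-1}B_j^*,\qquad y_{j-1}=-(P_j+S_{j-1})^{-1}B_j^*y_j .
\]
The number $E_j:=\ip{y_j}{S_jy_j}$ is the energy of the solution inside interface $j$, so $E_0\le E_1\le\cdots\le E_m$. Suppose that each step contracts by a factor $q<1$ except in $N$ directions. Discarding the exceptional directions of all steps would cost $mN$ dimensions. The next proposition shows that $2N$ are enough.

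\begin{prop}\label{prop:det}
Let $E_0\le E_1\le\cdots\le E_m$ be positive semidefinite Hermitian forms on a Hilbert space $\cM$, with $E_m(u)\le\norm{u}^2$. Let $q\in(0,1)$ and let $N\ge1$ be an integer. Suppose that for each $j=1,\ldots,m$ there is a subspace of codimension at most $N$ on which $E_{j-1}\le qE_j$. Then there is a subspace $\Psi$ with $\dim\Psi<2N$ such that
\[
E_0(u)\le q^{m/2}\norm{u}^2\qquad\forall\,u\perp\Psi .
\]
\end{prop}
\proof Let $\Psi$ be the spectral subspace, for the interval $(q^{m/2},\infty)$, of the self-adjoint operator that represents $E_0$. Only the bound on its dimension needs proof. Suppose that $\Psi$ contains a subspace $U$ of dimension $2N$. Then $E_0(u)>q^{m/2}E_m(u)$ for all nonzero $u\in U$, and all the $E_j$ are positive definite on $U$. Let $\Gamma_j$ be the Gram matrix of $E_j$ in a fixed basis of $U$. The eigenvalues of $\Gamma_j^{-1}\Gamma_{j-1}$ lie in $(0,1]$, and at least $N$ of them are at most $q$, by the min-max principle. Hence
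\[
\det(\Gamma_m^{-1}\Gamma_0)=\prod_{j=1}^m\det(\Gamma_j^{-1}\Gamma_{j-1})\le q^{mN}.
\]
But all $2N$ eigenvalues of $\Gamma_m^{-1}\Gamma_0$ exceed $q^{m/2}$, which is a contradiction. \qed

We now fix the layers. For an integer $J\ge1$, put
\begin{equation}\label{eq:layers}
\delta:=1/J,\qquad r_j:=1+3j\delta,\qquad \Sigma_j:=D_{r_j}\setminus\overline{D}_{r_{j-1}}.
\end{equation}
The following proposition is the only place where the nature of $V$ matters.

\begin{prop}\label{prop:cut}
There is an integer $C_1\ge1$ with the following property. For every $j\ge1$ with $r_j\le2$ there are a linear map $\chi_j:V\to V$ and a subspace $\cK_j\subset V$ of codimension at most $C_1J^{d-1}$ such that, for $u\in\cK_j$,
\begin{equation}\label{eq:cut}
\begin{array}{c}
\chi_ju=u\ \mbox{ on }D_{r_{j-1}},\qquad \chi_ju=0\ \mbox{ outside }D_{r_j},\\[5pt]
\norm{\nabla\chi_ju}_{L^2(\Sigma_j)}\le C_1\norm{\nabla u}_{L^2(\Sigma_j)},\qquad \norm{\chi_ju}_{L^2(\Sigma_j)}\le C_1\norm{u}_{L^2(\Sigma_j)}.
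\end{array}
\end{equation}
The same is true with $V(D)$ as the domain of $\chi_j$, for any cube $D\supset D_{r_j}$.
\end{prop}
\proof Write $r=r_{j-1}$. Up to a null set, $\Sigma_j$ is a union of at most $CJ^{d-1}$ cubes of the grid of side $\delta$. We require $u$ to have mean zero on each of them. The Poincar\'e inequality then gives
\begin{equation}\label{eq:poin}
\norm{u}_{L^2(\Sigma_j)}\le\delta\norm{\nabla u}_{L^2(\Sigma_j)}.
\end{equation}
Let $Z:=\{r+\delta\le|x|_\infty\le r+2\delta\}$. Let $\eta$ be continuous, equal to $1$ on $D_{r+\delta}$, equal to $0$ outside $D_{r+2\delta}$, and affine in $|x|_\infty$ on $Z$. In case (C) take $\chi_ju:=\eta u$. Then \eqref{eq:cut} follows from \eqref{eq:poin} and $|\nabla\eta|\le1/\delta$.

In case (F) let $\chi_ju$ be the nodal interpolant of $\eta u$. It belongs to $V$, because zero nodal values remain zero. On an element that misses $Z$ we have $\eta\equiv1$ or $\eta\equiv0$, so that $\chi_ju=u$ or $\chi_ju=0$ there. An element $K$ that meets $Z$ will be called large if ${\rm diam}\,K>\delta$, and small otherwise.

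Shrink a large element, about one of its points in $Z$, until its diameter is $\delta$. The result lies in $K\cap\overline\Sigma_j$ and has volume at least $\varsigma\delta^d$. So there are at most $CJ^{d-1}$ large elements. We require in addition that $u$ vanish on all of them, which amounts to at most $CJ^{d-1}$ linear conditions and gives $\chi_ju=u=0$ there.

A small element lies in $\overline\Sigma_j$. Fix $x_K\in K$. On $K$, the function $\chi_ju-\eta(x_K)u$ is a polynomial whose nodal values are bounded by $\delta^{-1}({\rm diam}\,K)\norm{u}_{L^\infty(K)}$. By scaling and the equivalence of norms on polynomials,
\[
\norm{\nabla\chi_ju}_{L^2(K)}\le\norm{\nabla u}_{L^2(K)}+C\delta^{-1}\norm{u}_{L^2(K)},\qquad \norm{\chi_ju}_{L^2(K)}\le C\norm{u}_{L^2(K)}.
\]
Summing over the small elements and using \eqref{eq:poin}, we get \eqref{eq:cut}.

In both cases, $\chi_ju$ and the constraints depend only on $u|_{D_{r_j}}$, and continuously in the $H^1$ norm. The last assertion follows. \qed

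Combining the two propositions gives our result for \eqref{eq:diff}.

\begin{theorem}\label{thm:width}
Let $I\preceq A\preceq\kappa I$, $w\in(0,1]$, $D=D_{1+w}$ and $n\ge0$. Put
\[
\varepsilon_n:=2\exp\big(-c\,w\,n^{1/(d-1)}/\sqrt\kappa\,\big).
\]
There is a subspace $\Psi_n\subset\cH(D)$ of dimension at most $n$ such that $\norm{u}_{A,D_1}\le\varepsilon_n\norm{u}_{A,D}$ for every $u\in\cH(D)$ that is orthogonal to $\Psi_n$ in the energy product of $D$. In particular, $d_n\le\varepsilon_n$.
\end{theorem}
\proof Let $J:=\lfloor(n/(2C_1))^{1/(d-1)}\rfloor$ and $m:=\lfloor wJ/3\rfloor$, so that
\begin{equation}\label{eq:m}
m\ge\frac w3\Big(\frac n{2C_1}\Big)^{1/(d-1)}-\frac43 .
\end{equation}
Suppose first that $m\ge1$. Then $r_m\le1+w$. By the Poincar\'e inequality on $D$, the space $\cH(D)$, taken modulo the constants that it contains, is a Hilbert space under $\norm{\cdot}_{A,D}$. Put $E_j(u):=\norm{u}^2_{A,D_{r_j}}$. For $u\in\cH(D)\cap\cK_j$ we may test the equation with $\chi_ju$. By \eqref{eq:cut},
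\[
E_{j-1}(u)=-\int_{\Sigma_j}A\nabla u\cdot\nabla\overline{\chi_ju}\le\norm{u}_{A,\Sigma_j}\norm{\chi_ju}_{A,\Sigma_j}\le C_1\sqrt\kappa\,\big(E_j(u)-E_{j-1}(u)\big).
\]
Hence $E_{j-1}(u)\le qE_j(u)$, where
\[
q:=\big(1+(C_1\sqrt\kappa)^{-1}\big)^{-1}\le\exp\big(-1/(2C_1\sqrt\kappa)\big).
\]
Proposition \ref{prop:det}, with $N=C_1J^{d-1}\le n/2$, provides $\Psi_n$ with
\[
\norm{u}_{A,D_1}\le\exp\big(-m/(8C_1\sqrt\kappa)\big)\norm{u}_{A,D}\qquad\forall\,u\perp\Psi_n .
\]
If $m=0$, this inequality holds with $\Psi_n=\{0\}$. The first claim now follows from \eqref{eq:m} and $e^{1/6}<2$. For the second, apply the first to $u-\psi$, where $\psi$ is the orthogonal projection of $u$ onto $\Psi_n$. \qed

\begin{remark}
{\rm (i)} Intersecting the subspaces $\cK_j$ costs order $J^d$ dimensions and gives the exponent $1/d$. The whole gain comes from Proposition \ref{prop:det}.
{\rm (ii)} No relation between $n$ and the local mesh size is needed in case {\rm (F)}.
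{\rm (iii)} The hypotheses are invariant under translations and dilations, so the theorem applies to any two concentric cubes whose sides have the ratio $1+w$.
\end{remark}

\section{A Schur complement based sweep with a semi-proximal term}\label{sec:semi}

We turn to the form \eqref{eq:form}. On any set $S$, its integral is bounded by $2\beta\norm{u}_S\norm{v}_S$. The form need not be coercive, even on the region between $X$ and $Y$, so the sweep does not apply as it stands. Making it coercive on all of that region requires a perturbation of rank $k^d$ in general. We shall perturb it only on a shell, whose width is chosen at the end.

Fix integers $J\ge k$ and $m\ge2$ with $r_m\le2$, in the notation \eqref{eq:layers}. Put
\[
\Sigma:=D_{r_m}\setminus\overline D_1,\qquad V_0:=\{\varphi\in V:\ \varphi=0\mbox{ outside }\Sigma\}.
\]
Consider the open cubes of a grid of side $h:=1/(3\beta k)$ that meet $\Sigma$, and call them cells. Let $\Pi$ replace a function by its mean on each cell and by zero elsewhere. The semi-proximal term and the modified form are
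\[
\cT(u,v):=2\beta^2k^2\int\Pi u\,\overline{\Pi v},\qquad \ha:=a+\cT .
\]
Comparing volumes, we see that at most $Ck^{d-1}$ cells meet any one layer $\Sigma_j$, and that
\begin{equation}\label{eq:rank}
{\rm rank}\,\Pi\le C\big(k^dm/J+k^{d-1}\big).
\end{equation}

\begin{prop}\label{prop:coer}
We have $|\ha(u,v)|\le4\beta^2\norm{u}\norm{v}$ on $V$, and ${\rm Re}\,\ha(\varphi,\varphi)\ge\frac14\norm{\varphi}^2$ on $V_0$.
\end{prop}
\proof The first bound is immediate. For $\varphi\in V_0$, condition \eqref{eq:coef} and Young's inequality give
\[
{\rm Re}\,a(\varphi,\varphi)\ge\tfrac12\norm{\nabla\varphi}_{L^2}^2-\tfrac32\beta^2k^2\norm{\varphi}_{L^2}^2 .
\]
The Poincar\'e inequality on the cells gives $\norm{\Pi\varphi}_{L^2}^2\ge\norm{\varphi}_{L^2}^2-h^2\norm{\nabla\varphi}_{L^2}^2$. Since $2\beta^2k^2h^2=2/9$ and $\frac12-\frac29>\frac14$, the second bound follows. \qed

The solutions of the modified equation in the shell form the space
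\[
\cM:=\{z\in V:\ \ha(z,\varphi)=0\ \ \forall\varphi\in V_0\}.
\]
Let $\cM^{\rm in}$ consist of the $z\in\cM$ that vanish on $D_1$, and $\cM^{\rm out}$ of those that vanish outside $D_{r_m}$. Most elements of the first space decay inwards, and most elements of the second decay outwards.

\begin{prop}\label{prop:decay}
There are a constant $q\in(0,1)$ and subspaces $\cM_0^{\rm in}\subset\cM^{\rm in}$, $\cM_0^{\rm out}\subset\cM^{\rm out}$, each of codimension at most $CJ^{d-1}$, such that
\[
\norm{z}_{\Sigma_1}\le q^{(m-1)/4}\norm{z}\quad\forall z\in\cM_0^{\rm in},\qquad
\norm{z}_{\Sigma_m}\le q^{(m-1)/4}\norm{z}\quad\forall z\in\cM_0^{\rm out}.
\]
\end{prop}
\proof Fix $j\in\{1,\ldots,m\}$. For $z\in\cM^{\rm in}\cap\cK_j$ put $\varphi:=\chi_jz$, and for $z\in\cM^{\rm out}\cap\cK_j$ put $\varphi:=z-\chi_jz$. In both cases $\varphi\in V_0$. Moreover, $\varphi$ vanishes on one side of $\Sigma_j$, and $\varphi-z$ vanishes on the other side.

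Require also that $\varphi$ have mean zero on every cell that meets $\Sigma_j$. Since $k\le J$, we have now imposed at most $CJ^{d-1}$ linear conditions on $z$. Every other cell lies on one side of $\Sigma_j$, so $\cT(\varphi-z,\varphi)=0$. The integrand of $a(\varphi-z,\varphi)$ vanishes outside $\Sigma_j$. By Proposition \ref{prop:coer}, the equation for $z$, and \eqref{eq:cut},
\[
\tfrac14\norm{\varphi}^2\le{\rm Re}\,\ha(\varphi,\varphi)={\rm Re}\,a(\varphi-z,\varphi)\le2\beta C_1(1+C_1)\norm{z}_{\Sigma_j}^2 .
\]
Put $C_2:=8\beta C_1(1+C_1)$ and $q:=C_2/(1+C_2)$.

In the first case, $\varphi=z$ on $D_{r_{j-1}}$, so $\norm{z}^2_{D_{r_{j-1}}}\le q\norm{z}^2_{D_{r_j}}$. Apply Proposition \ref{prop:det} on $\cM^{\rm in}$ to the forms $\norm{z}^2_{D_{r_j}}$, $j=1,\ldots,m$. The smallest of them equals $\norm{z}^2_{\Sigma_1}$.

In the second case, $\varphi=z$ outside $D_{r_j}$, so $\norm{z}^2_{\R^d\setminus D_{r_j}}\le q\norm{z}^2_{\R^d\setminus D_{r_{j-1}}}$. Apply Proposition \ref{prop:det} on $\cM^{\rm out}$ to the forms $\norm{z}^2_{\R^d\setminus D_{r_j}}$, $j=m-1,\ldots,0$. The smallest of them equals $\norm{z}^2_{\Sigma_m}$. \qed

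A solution of the original equation on which $\cT$ vanishes can be split into two such waves.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
{\bf Procedure SPLIT: a semi-proximal splitting across the shell.}\\
Let $u=Gg$, where $g$ is supported in $Y$. Assume that $u\in\cK_1$ and $\Pi u=0$.
\begin{description}
\item[Step 1.] Find $z\in V_0$ such that $\ha(z,\varphi)=-\ha(\chi_1u,\varphi)$ for all $\varphi\in V_0$.
\item[Step 2.] Set $\uout:=\chi_1u+z$ and $\uin:=u-\uout$.
\end{description}}}
\medskip

By Proposition \ref{prop:coer} and the Lax--Milgram lemma, Step 1 has a unique solution. Both $\uout$ and $\uin$ depend linearly on $u$ and have norms at most $C\norm{u}$. By construction $\uout\in\cM^{\rm out}$, and $\uout=u$ on $D_1$. Elements of $V_0$ vanish on $Y$ and $\Pi u=0$, so $u\in\cM$. Therefore $\uin\in\cM^{\rm in}$. The next proposition shows that $X$ sees each of these waves only after it has crossed the shell.

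\begin{prop}\label{prop:flux}
Let $u$ be as in Procedure SPLIT. Let $f\in V$ be orthogonal to all elements of $V$ that vanish on $X$, and put $v:=G^*f$. If $v\in\cK_1\cap\cK_m$ and $\Pi v=\Pi\chi_1v=\Pi\chi_mv=0$, then
\begin{equation}\label{eq:flux}
\ip{u}{f}=a(\uout,v-\chi_mv)-a(\uin,\chi_1v),
\end{equation}
and consequently $|\ip{u}{f}|\le C\big(\norm{\uout}_{\Sigma_m}+\norm{\uin}_{\Sigma_1}\big)\norm{v}$.
\end{prop}
\proof By the definition of $v$, we have $a(\varphi,v)=\ip{\varphi}{f}$ for all $\varphi\in V$. Since $\uin$ vanishes on $X$ and $\Pi v=0$,
\[
\ip{u}{f}=\ip{\uout}{f}=a(\uout,v)=\ha(\uout,v).
\]
Write $v=\chi_1v+(\chi_mv-\chi_1v)+(v-\chi_mv)$. The middle term lies in $V_0$ and contributes nothing, because $\uout\in\cM$. The other two terms are annihilated by $\Pi$. Thus
\[
\ip{u}{f}=a(\uout,\chi_1v)+a(\uout,v-\chi_mv).
\]
As $\chi_1v$ vanishes on $Y$, we have $a(u,\chi_1v)=0$, that is, $a(\uout,\chi_1v)=-a(\uin,\chi_1v)$. This proves \eqref{eq:flux}. The two integrands in \eqref{eq:flux} vanish outside $\Sigma_m$ and $\Sigma_1$, respectively, so the estimate follows from \eqref{eq:cut}. \qed

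It remains to balance the rank of the semi-proximal term against the number of layers.

\begin{theorem}\label{thm:green}
Under \eqref{eq:coef}, for every $n\ge0$,
\begin{equation}\label{eq:green}
s_{n+1}(G_{XY})\le C\Lambda^2\exp\Big(-c\,n^{1/(d-1)}\min\{1,n/k^d\}\Big).
\end{equation}
In particular, if $L\ge1$ and $\Lambda\le e^L$, then the $e^{-L}$-rank of $G_{XY}$ is at most
\[
C\big(k^{d-1}L^{(d-1)/d}+L^{d-1}\big).
\]
\end{theorem}
\proof First let $J$ and $m$ be as at the beginning of this section. For $\phi\in H^1(X)$, define $f\in V$ by $\ip{\varphi}{f}=\ip{\varphi}{\phi}_X$ for all $\varphi\in V$. Then $\norm{f}\le\norm{\phi}_X$, the element $f$ is admissible in Proposition \ref{prop:flux}, and $\ip{G_{XY}g}{\phi}_X=\ip{Gg}{f}$.

Impose on $g$ the conditions of Procedure SPLIT, together with $\uin\in\cM_0^{\rm in}$ and $\uout\in\cM_0^{\rm out}$. Impose on $\phi$ the conditions of Proposition \ref{prop:flux}. All these conditions are linear. By \eqref{eq:rank} and $k\le J$, their total number is at most $C_3(J^{d-1}+k^dm/J)$ for some $C_3\ge1$. Under them, Propositions \ref{prop:decay} and \ref{prop:flux} give
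\[
|\ip{G_{XY}g}{\phi}_X|\le Cq^{(m-1)/4}\norm{u}\norm{v}\le C\Lambda^2q^{(m-1)/4}\norm{g}\norm{\phi}_X .
\]

Given $n$, we now choose
\[
\vartheta:=\min\{1,n/k^d\},\qquad J:=\lfloor(n/(2C_3))^{1/(d-1)}\rfloor,\qquad m:=\lfloor\vartheta J/(3C_3)\rfloor .
\]
Suppose that $J\ge k$ and $m\ge2$. Then $r_m\le2$ and $C_3(J^{d-1}+k^dm/J)\le n$. Hence $s_{n+1}(G_{XY})\le C\Lambda^2q^{(m-1)/4}$, and \eqref{eq:green} follows because $m\ge c\,\vartheta n^{1/(d-1)}-C$.

If $J<k$, then $n\le Ck^{d-1}$, and so $\vartheta n^{1/(d-1)}\le n^{d/(d-1)}/k^d\le C$. If $m\le1$, then again $\vartheta n^{1/(d-1)}\le C$. In these two cases \eqref{eq:green} follows from $s_1(G_{XY})\le\Lambda\le2\beta\Lambda^2$, where we used $\norm{G^{-1}}\le2\beta$.

Finally, if $\Lambda\le e^L$, the right side of \eqref{eq:green} is at most $e^{-L}$ as soon as $n^{1/(d-1)}\ge CL$ and $n^{d/(d-1)}\ge Ck^dL$. \qed

\begin{remark}
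For a uniformly well-posed problem with $k=1$, symmetric or not, the $\varepsilon$-rank is $O(\log^{d-1}(1/\varepsilon))$. If $\Lambda$ and $1/\varepsilon$ grow polynomially with $k$, it is $O(k^{d-1}(\log k)^{(d-1)/d})$. Both statements apply to Galerkin discretizations, with $\Lambda$ the discrete stability constant.
\end{remark}

\section{Lower bounds and applications}\label{sec:ex}

\subsection{Lower bounds for waveguides}

In this subsection we are in case (C). We write $x=(x',t)\in\R^{d-1}\times\R$ and $\Omega_0:=(-1,1)^{d-1}\times\R$. For $\nu\in\{1,2,\ldots\}^{d-1}$, let $e_\nu$ be the $L^2$-normalized Dirichlet eigenfunction of $(-1,1)^{d-1}$, of product form, with eigenvalue $\pi^2|\nu|^2/4$.

\begin{prop}\label{prop:lowwidth}
Let $\Omega=\Omega_0$ and $A={\rm diag}(1,\ldots,1,\kappa)$. For $n\ge1$ and $w\in(0,1]$,
\[
d_n\ge2^{-1/2}\exp\big(-C\,w\,n^{1/(d-1)}/\sqrt\kappa\,\big).
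\]
\end{prop}
\proof Put $\gamma_\nu:=\pi|\nu|/(2\sqrt\kappa)$. The functions $u_\nu:=e_\nu(x')e^{\gamma_\nu t}$ belong to $\cH(D_{1+w})$. For $r\ge1$ they are orthogonal in the energy product of $D_r$, and $\norm{u_\nu}^2_{A,D_r}=2\kappa\gamma_\nu\sinh(2\gamma_\nu r)$. Hence
\[
\frac{\norm{u_\nu}^2_{A,D_1}}{\norm{u_\nu}^2_{A,D_{1+w}}}=\frac{\sinh(2\gamma_\nu)}{\sinh(2\gamma_\nu(1+w))}\ge\frac{e^{-2\gamma_\nu w}}{1+w}.
\]
At least $n+1$ indices satisfy $|\nu|\le Cn^{1/(d-1)}$. The span of the corresponding $u_\nu$ contains a nonzero element that is orthogonal on $D_1$ to any given space of dimension $n$. \qed

We next show that Theorem \ref{thm:green} is sharp. The factor $L^{(d-1)/d}$ is caused by channels that are much thinner than a wavelength, but that widen periodically into resonant cavities.

\begin{prop}\label{prop:neck}
There is a constant $C_4\ge1$, depending only on $d$, with the following property. For every $k\ge1$ and every integer $s\ge1$ there is a problem \eqref{eq:form} with real coefficients and $b=0$, satisfying \eqref{eq:coef} with $\beta=C_4$, such that
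\[
\Lambda\le C_4k^2\exp(C_4s^d),\qquad s_n(G_{XY})\ge1/C_4\quad\mbox{for }n=(\lfloor k\rfloor s)^{d-1}.
\]
\end{prop}
\proof All constants in this proof depend only on $d$. We divide the proof into three parts.

{\bf Part one: the channels.} Let $M:=\lfloor k\rfloor$. To the intervals $I_j:=[j/M,(j+1)/M)$, $j\in\mathbb Z$, assign multi-indices $\iota(j)\in\{1,\ldots,s\}^{d-1}$, running through all of them with period $s^{d-1}$. Let $\theta(t)$ be continuous, equal to $0$ at the ends of each $I_j$, equal to $1$ on its middle third, and affine on the other two thirds. For $l=1,\ldots,d-1$, cut the range $(-1,1)$ of $x_l$ into $M$ equal intervals. At height $t\in I_j$, cut each of these into $s$ consecutive pieces, of lengths
\[
\frac1M\Big(\frac{2-\theta(t)}s+\theta(t)\,{\bf 1}_{\{i=\iota_l(j)\}}\Big),\qquad i=1,\ldots,s.
\]
These lengths add up to $2/M$ and are at least $1/(Ms)$. The lengths and the endpoints of the pieces are $3$-Lipschitz in $t$. Taking products over $l$, we obtain $n=(Ms)^{d-1}$ disjoint open channels in $\Omega_0$, each of the form
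\[
\{x:\ x_l=p_l(t)+\rho_l(t)\xi_l,\ \ \xi\in(0,1)^{d-1},\ t\in\R\}.
\]
Let $\Omega$ be their union. The problem decouples over the channels, and we fix one of them.

Put $\sigma_l:=p_l'+\rho_l'\xi_l$, so that $|\sigma_l|\le3$. Define a real symmetric $A$ by $A\zeta\cdot\zeta=|\zeta'|^2+(\zeta_d+\sigma\cdot\zeta')^2$, and put $A=I$ outside $\Omega$. Then $cI\preceq A\preceq CI$. In the coordinates $(\xi,t)$,
\[
a(u,u)=\iint\Big(|\partial_tu|^2+\sum_l\rho_l^{-2}|\partial_{\xi_l}u|^2+b_0|u|^2\Big)\Theta\,d\xi\,dt,\qquad\Theta:=\prod_l\rho_l .
\]

{\bf Part two: tuning.} Put $P:=\pi^2\sum_l\rho_l^{-2}$. Let $\lambda>0$ be the lowest eigenvalue, and $\psi>0$ the eigenfunction, of the problem
\[
-(\Theta\psi')'+\Theta P\psi=\lambda\Theta\psi,\qquad\psi\mbox{ periodic with period }s^{d-1}/M .
\]
Each period contains an interval of length $1/(3M)$ on which all the $\rho_l$ are constant and at least $1/M$. A test function supported there gives $\lambda\le CM^2$.

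The periodic Lipschitz function $y:=\psi'/\psi$ satisfies $y'=P-\lambda-y^2-(\Theta'/\Theta)y$, where $P\le C(Ms)^2$ and $|\Theta'/\Theta|\le CMs$. So there is $B\le CMs$ such that $y$ decreases strictly on each component of $\{|y|>B\}$. A periodic continuous function cannot do so on a nonempty component, and hence $|y|\le B$. The weight $\omega:=\Theta\psi^2$ therefore satisfies $|(\log\omega)'|\le CMs$. Integrating over one period and normalizing $\psi$, we get
\[
1\le\omega\le W:=\exp(Cs^d).
\]
On this channel set $b_0:=\mu-\lambda$, where $\mu:=(15W)^{-2}$. Then $|b_0|\le Ck^2$. For $U\in H^1(\R)$, integration by parts gives
\begin{equation}\label{eq:ground}
\int\big(|(\psi U)'|^2+(P+b_0)|\psi U|^2\big)\Theta\,dt=\int\omega\big(|U'|^2+\mu|U|^2\big)\,dt .
\end{equation}
Together with the Poincar\'e inequality in $\xi$, this shows that $a(u,u)\ge\mu\norm{u}_{L^2}^2$. We also have $a(u,u)\ge c\norm{\nabla u}_{L^2}^2-Ck^2\norm{u}_{L^2}^2$. Thus $\norm{u}^2\le Ck^2\mu^{-1}a(u,u)$, and $\Lambda\le Ck^2W^2$.

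{\bf Part three: transmission.} Let $e(\xi):=\prod_l\sqrt2\sin(\pi\xi_l)$, and take the $L^2$ source $g:=e\psi{\bf 1}_{(2,3)}(t)$, which is supported in $Y$. Its squared $L^2$ norm is $m_0:=\int_2^3\omega\ge1$. By \eqref{eq:ground} the solution is $u=e\psi U$, where $U\in H^1(\R)$ solves
\[
-(\omega U')'+\mu\omega U=\omega{\bf 1}_{(2,3)}.
\]
The maximum principle gives $U\ge0$. Testing with cut-off functions that tend to $1$ gives $\int\mu\omega U=m_0$. Consequently
\[
\omega U'(t)=\int_{-\infty}^t\mu\omega U-\int_{-\infty}^t\omega{\bf 1}_{(2,3)}\in[-m_0,m_0],
\]
so that $|U'|\le m_0$.

The function $\tau(t):=\exp(-\sqrt\mu\,{\rm dist}(t,[2,3]))$ satisfies $\int\omega(\tau'^2+\mu\tau^2)\le3W\sqrt\mu=1/5$. Testing the equation with $\tau$ and with $U$, and using the Cauchy--Schwarz inequality, we find $m_0^2\le\frac15\int_2^3\omega U$. Thus $U\ge5m_0$ at some point of $[2,3]$, and so $U\ge m_0$ on $(-1,1)$. It follows that
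\[
\norm{u}_{L^2(X)}^2=\int_{-1}^1\omega U^2\ge m_0=\norm{g}_{L^2}^2 .
\]
Since $k\ge1$, an $L^2$ source has norm at most $\norm{g}_{L^2}$ as an element of $V$, and $\norm{u}_X\ge\norm{u}_{L^2(X)}$. The $n$ channels are disjoint, and therefore $s_n(G_{XY})\ge1$. Finally, we multiply $a$ by a constant to arrange that $A\succeq I$. \qed

\begin{theorem}\label{thm:sharp}
Let $R(k,L)$ be the largest $e^{-L}$-rank of $G_{XY}$ among all problems \eqref{eq:form}--\eqref{eq:coef} of type {\rm (C)} with $\Lambda\le e^L$. There is $C_0$, depending only on $d$, such that for $\beta\ge C_0$, $k\ge1$ and $L\ge C_0\log(2k)$,
\[
c\big(k^{d-1}L^{(d-1)/d}+L^{d-1}\big)\le R(k,L)\le C\big(k^{d-1}L^{(d-1)/d}+L^{d-1}\big).
\]
\end{theorem}
\proof The upper bound is Theorem \ref{thm:green}. For the first term of the lower bound, use Proposition \ref{prop:neck} with $s=\lfloor(L/(2C_4))^{1/d}\rfloor$. If $C_0$ is large, then $s\ge1$, $\Lambda\le e^L$ and $1/C_4>e^{-L}$.

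For the second term, take $\Omega=\Omega_0$, $A=I$, $b=0$ and $b_0=0$. Then $\Lambda\le Ck^2\le e^L$. With $\gamma=\pi|\nu|/2$, the source $e_\nu{\bf 1}_{(2,3)}(t)$ produces the solution
\[
e_\nu(x')\int_2^3\frac{e^{-\gamma|t-t'|}}{2\gamma}\,dt',
\]
whose second factor is at least $e^{-4\gamma}/(2\gamma)$ for $|t|<1$. These sources are orthogonal in $L^2$, and so are the solutions on $X$. Using all $\nu\in\{1,\ldots,J\}^{d-1}$, we get $s_{J^{d-1}}(G_{XY})\ge e^{-CJ}$. This exceeds $e^{-L}$ for $J=\lfloor L/(2C)\rfloor$. \qed

\subsection{Inverses and Schur complements of stiffness matrices}

Consider \eqref{eq:diff} in case (F), with nodal basis $\{\varphi_i\}$ and stiffness matrix ${\bf K}$. Let $\cI$ and $\cJ$ be index sets such that, after a translation and a dilation, $\varphi_i$ vanishes outside $D_1$ for $i\in\cI$, and $\varphi_j$ vanishes on $D_{1+w}$ for $j\in\cJ$. The admissible blocks of a hierarchical matrix are of this kind, up to transposition, with $w$ bounded below.

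\begin{corollary}\label{cor:fem}
Let ${\bf Z}$ be either ${\bf K}^{-1}$, or the Schur complement of ${\bf K}$ obtained by eliminating any set of unknowns disjoint from $\cI\cup\cJ$. Then
\[
s_{n+1}\big({\bf Z}_{\cI\cI}^{-1/2}{\bf Z}_{\cI\cJ}{\bf Z}_{\cJ\cJ}^{-1/2}\big)\le C\sqrt\kappa\,\exp\big(-c\,w\,n^{1/(d-1)}/\sqrt\kappa\,\big).
\]
In particular, the same bound holds for $s_{n+1}({\bf Z}_{\cI\cJ})/\norm{{\bf Z}}$.
\end{corollary}
\proof Let $D':=D_{1+w/2}$ and $D:=D_{1+w}$. Write $a$ for the energy product and $\norm{\cdot}_A$ for its norm. Let $\chi:=\chi_1$ be the map of Proposition \ref{prop:cut} for $J=\lceil6/w\rceil$. On the subspace $\cK_1$, of codimension $N\le Cw^{1-d}$, the function $\chi u$ vanishes outside $D'$ and satisfies $\norm{\chi u}_A\le C_1\sqrt\kappa\,\norm{u}_{A,D'}$. Let $x$ and $y$ be vectors supported on $\cI$ and $\cJ$.

If ${\bf Z}={\bf K}^{-1}$, let $v$ and $u$ have the coefficient vectors ${\bf K}^{-1}x$ and ${\bf K}^{-1}y$. Then $u|_D\in\cH(D)$. The number $a(u,v)$ depends on $u$ only through its nodal values on $\cI$, so $a(u,v)=a(\chi u,v)$. In this case we impose $u\in\cK_1$.

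If ${\bf Z}$ is a Schur complement, let $V_e$ be the span of the eliminated basis functions. Let $v\in\sum x_i\varphi_i+V_e$ and $u\in\sum y_j\varphi_j+V_e$ be $a$-orthogonal to $V_e$. Then $u|_D$ belongs to the space $\cH(D)$ built from $V_e$, which is again of type (F). Also $\chi v-v\in V_e$, so $a(u,v)=a(u,\chi v)$. In this case we impose $v\in\cK_1$.

In both cases $\norm{v}_A^2=x^T{\bf Z}x$, $\norm{u}_A^2=y^T{\bf Z}y$, and
\[
|x^T{\bf Z}y|=|a(u,v)|\le C_1\sqrt\kappa\,\norm{u}_{A,D'}\norm{v}_A .
\]
Apply Theorem \ref{thm:width} to the cubes $D'\subset D$, whose relative overlap is at least $w/3$, by imposing $n-N$ further conditions on $y$. This proves the claim for $n\ge2N$. For $n<2N$ we have $wn^{1/(d-1)}\le C$, and the claim holds because the normalized block has norm at most $1$. \qed

Thus rank $O(\log^{d-1}(1/\varepsilon))$ is enough on every admissible block, at every stage of Gaussian elimination in any order, with no factor that depends on the mesh size.

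\subsection{Super-localization in numerical homogenization}

Consider \eqref{eq:diff} with $\Omega=(0,1)^d$ and $V=H_0^1(\Omega)$. Take the uniform Cartesian mesh of side $H$, and an integer $\ell$ with $2\le\ell\le1/H$. The patch $\omega_T$ of a cell $T$ is the intersection of $\Omega$ with the concentric cube of side $(2\ell+1)H$. Put
\[
\sigma_\ell:=\sqrt\kappa\,\exp\big(-c\,\ell^{d/(d-1)}/\sqrt\kappa\,\big).
\]
Part (i) below bounds the quantity whose super-exponential decay was conjectured in \cite{HP}.

\begin{corollary}\label{cor:slod}
\begin{enumerate}
\item[{\rm (i)}] For every cell $T$ there is a piecewise constant function $g$ on $\omega_T$, with $\norm{g}_{L^2}=1$, such that $|\int gv|\le C\sigma_\ell\norm{\nabla v}_{L^2(\omega_T)}$ for all $v\in H^1(\omega_T)$ that vanish on $\partial\Omega\cap\partial\omega_T$ and satisfy ${\rm div}(A\nabla v)=0$ in $\omega_T$.
\item[{\rm (ii)}] There is a subspace $V_\ell\subset V$, spanned by at most $CH^{-d}$ functions supported in cubes of side $2\ell H$, such that for every $g\in L^2(\Omega)$ the solution of \eqref{eq:diff} satisfies
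\[
\inf_{v\in V_\ell}\norm{u-v}_{A,\Omega}\le C(H+\sigma_\ell)\norm{g}_{L^2}.
\]
\end{enumerate}
\end{corollary}
\proof (i) Let $D'$ be the cube concentric with $T$ of side $(2\lfloor\ell/2\rfloor+1)H$. Its dilate by $3/2$ is compactly contained in the cube that defines $\omega_T$. So Theorem \ref{thm:width} applies to $v$ on $D'$ and this dilate, with $w=1/2$. The cube $D'$ contains $n_0\ge\max\{4,(\ell/2)^d\}$ cells of the mesh. Take $n=n_0-2$. There is a normalized piecewise constant $g$, supported on these cells, that is $L^2$-orthogonal to $\Psi_n$ and to the constants. Let $\psi\in\Psi_n$ be the approximation of $v$. By the Poincar\'e inequality on $D'$,
\[
\Big|\int gv\Big|=\Big|\int g(v-\psi)\Big|\le C\norm{\nabla(v-\psi)}_{L^2(D')}\le C\varepsilon_n\sqrt\kappa\,\norm{\nabla v}_{L^2(\omega_T)}.
\]
Since $n\ge c\ell^d$, the claim follows.

(ii) Let $u_H$ be the solution whose source is the cellwise mean of $g$. The Poincar\'e inequality gives $\norm{u-u_H}_{A,\Omega}\le CH\norm{g}_{L^2}$ and $\norm{u_H}_{A,\Omega}\le C\norm{g}_{L^2}$. Put $\rho:=\ell H$. Let $\theta_z$, $z\in\rho\mathbb Z^d$, be the tensor product hat functions of the grid of side $\rho$. At most $(3/\rho)^d$ of them are nonzero on $\Omega$.

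For each of these, let $u_z$ be the energy projection of $u_H$ onto $H_0^1(\Omega\cap(z+D_{2\rho}))$. It solves a local problem with a piecewise constant source, so it lies in a fixed space of dimension at most $(4\ell)^d$. The difference $u_H-u_z$ lies in $\cH(z+D_{2\rho})$, and its energy there is at most that of $u_H$. By Theorem \ref{thm:width} with $w=1$ and $n=\ell^d$, there is $\psi_z$ in a fixed space of dimension at most $n$ such that $e_z:=u_H-u_z-\psi_z$ satisfies
\[
\norm{e_z}_{A,z+D_\rho}\le\varepsilon_n\norm{u_H}_{A,z+D_{2\rho}}.
\]
If $z+D_\rho\subset\Omega$, add a constant to $\psi_z$ so that $e_z$ has mean zero on $z+D_\rho$. Otherwise $e_z$ vanishes near one face of this cube. In both cases $\norm{e_z}_{L^2(z+D_\rho)}\le C\rho\norm{\nabla e_z}_{L^2(z+D_\rho)}$, and hence $\norm{\theta_ze_z}_{A,\Omega}\le C\sqrt\kappa\,\norm{e_z}_{A,z+D_\rho}$.

Let $V_\ell$ be spanned by the products of the $\theta_z$ with these local spaces. Then $u_H-\sum_z\theta_ze_z\in V_\ell$, and the bounded overlap of the cubes gives $\norm{\sum_z\theta_ze_z}_{A,\Omega}\le C\sigma_\ell\norm{u_H}_{A,\Omega}$. \qed

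For fixed $\kappa$, accuracy $O(H)$ is therefore reached by $O(H^{-d})$ functions whose supports have diameter $O(H|\log H|^{(d-1)/d})$. The analysis of \cite{MP} needs diameter of order $H|\log H|$.

\section{Conclusions}\label{sec:concl}

We have shown that rough coefficients do not change the exponent $1/(d-1)$ of local approximation for second order elliptic problems, and we have found the exact order of the worst-case rank of separated blocks of the Green's operator at every wave number. The proofs use elimination by layers, a determinant estimate for the resulting product of contractions, and a semidefinite term of small rank.

Two questions are not answered here. First, the method of \cite{HP} takes exactly one source from each patch and needs these sources to form a stable basis. We have proved the decay but not this stability. Corollary \ref{cor:slod}(ii) avoids the issue at the cost of a constant factor in the dimension. Second, the example in Proposition \ref{prop:neck} uses thin Dirichlet walls. We do not know whether the factor $L^{(d-1)/d}$ is also necessary when no boundary lies between $X$ and $Y$.

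\end{document}
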